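\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\X}{\mathfrak X}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ext}{\mathcal Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Intersection Cohomology Gauges and Mazur's Theorem in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of odd characteristic. We attach to every projective variety $Z$ over $k$ a canonical coherent gauge, in the sense of Dodd, which plays the part of Saito's Hodge module $\IC_Z$. Neither a lift nor a resolution of $Z$ is required. The gauge comes from a smallest Frobenius-stable lattice in an arithmetic $\D$-module, and it recovers Saito's filtration when $Z$ is the reduction of a complex variety at a large prime. It provides a finitely generated integral intersection cohomology, together with intersection Hodge numbers, and we prove that the Newton polygon lies above the resulting Hodge polygon. We also construct such gauges with coefficients in an overconvergent $F$-isocrystal.
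\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the relation between Frobenius and the Hodge filtration on a singular variety in characteristic $p$. We first recall the smooth case, which was conjectured by Katz. Fix a perfect field $k$ of characteristic $p$, and put $W=W(k)$.

\begin{thm}[Mazur, Ogus; \cite{M}, {\cite[\S8]{BO}}]\label{classical}
Let $Z$ be smooth and proper over $k$. The Newton polygon of $H^i_{crys}(Z/W)$ lies on or above the polygon in which the slope $r$ occurs $\dim H^{i-r}(Z,\Omega^r_Z)$ times.
\end{thm}

For a singular variety the natural replacement for $H^i$ is intersection cohomology. Over $\mathbb C$, its Hodge numbers come from the filtration on Saito's Hodge module $\IC_Z$. Dodd \cite{D} introduced gauges over a ring of arithmetic differential operators, and showed that the reduction of this Hodge module at a large prime underlies such a gauge. He deduced Mazur's theorem for its cohomology. That construction starts from a resolution in characteristic zero, and it excludes a set of primes which depends on the variety.

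For a variety given over $k$, two parts of the picture exist. Abe and Caro \cite{AC} constructed $\IC_Z$ as an arithmetic $\D$-module with $p$ inverted. Modulo $p$, the parameter test module $\tau(\omega_Z)$ is an analogue of the first step of Saito's filtration, and Blickle \cite{Bl1} related it to an intersection homology module over the ring of all differential operators. Neither gives an integral structure or the remaining Hodge numbers. (For the difficulties of integral $p$-adic cohomology, and for constructions which assume resolution of singularities, see \cite{ACr,ESS}.) We shall construct both, for every projective $Z$ and every odd $p$.

From now on $p>2$. Let $\X$ be a smooth projective formal scheme over $W$, for instance projective space. Let $Z$ be a closed subvariety, of dimension $d$, of its special fibre $X$. Write $\D=\widehat\D^{(0)}_\X$. By Frobenius descent, $\IC_Z$ can be regarded as a coherent $\D_\Q$-module with a map $\gamma:\IC_Z\to F^*\IC_Z$. A \emph{lattice} is a coherent $\D$-submodule $N$ which spans, and $N$ is \emph{stable} if $\gamma(N)\subset F^*N$. Away from the singularities of $Z$ there is an evident stable lattice $B_Z$, the direct image of the structure sheaf of a local lift of $Z$.

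\begin{thm}\label{main}
1) Among the stable lattices in $\IC_Z$ which contain $B_Z$ near the generic point of $Z$, there is a smallest one, $N_Z$. It equals $B_Z$ away from the singularities of $Z$.

2) The sheaves
\[
\G_Z^i=\{m\in\IC_Z\mid p^im\in N_Z,\ \gamma(m)\in F^*N_Z\}
\]
form a coherent standard $F^{-1}$-gauge $\G_Z$. Consequently $N_Z/p$ has a good filtration $\Fil_\bullet$ and a conjugate filtration $C^\bullet$, with Cartier isomorphisms $\gr_C^i\cong F^*\gr_i^{\Fil}$. We have $\Fil_{-1}=0$, the sheaf $\Fil_0$ generates $N_Z/p$, and $\omega_X\otimes\Fil_0$ surjects onto $\tau(\omega_Z)$.

3) If $Z$ is the reduction of a complex variety at a sufficiently general closed point of a model, then $\G_Z$ is Dodd's gauge, and $\Fil_\bullet$ is the reduction of Saito's Hodge filtration.
\end{thm}

Let $\mathrm{DR}$ denote the de Rham complex, placed in degrees $-\dim X,\dots,0$ and filtered as usual. We set
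\begin{gather*}
IH^i(Z/W)=\mathbb H^{i-d}(\X,\mathrm{DR}\,N_Z),\qquad
I\Omega^r_Z=\gr^{\Fil}_{d-r}\mathrm{DR}(N_Z/p)[r-d],\\
h^{r,s}(Z)=\dim_k\mathbb H^s(X,I\Omega_Z^r).
\end{gather*}
The group $IH^i(Z/W)_\Q$ is the $p$-adic intersection cohomology of \cite{AC}, with Frobenius $\varphi=p^d\gamma^{-1}$ (see \cite{A} for the twist). If $k$ is finite, its Frobenius eigenvalues are those of $\ell$-adic intersection cohomology \cite[\S\S4.2--4.3]{AC}. If $Z$ is smooth, then $I\Omega^r_Z=\Omega^r_Z$. Thus the next result extends Theorem \ref{classical} to all projective varieties.

\begin{thm}\label{katz}
The $W$-modules $IH^i(Z/W)$ are finitely generated. The numbers $h^{r,s}(Z)$ are finite and almost all zero. Neither depends on the embedding of $Z$. Moreover:

1) The Newton polygon of $IH^i(Z/W)$ lies on or above the polygon in which the slope $r$ occurs $h^{r,i-r}(Z)$ times.

2) Suppose that $\operatorname{rank}IH^i(Z/W)=\sum_rh^{r,i-r}(Z)$ for all $i$. Then each $IH^i(Z/W)$ is torsion-free, and the $r$th step of the Hodge filtration on $IH^i(Z/W)/p$ is the image of $\{x\mid\varphi(x)\in p^rIH^i(Z/W)\}$.
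\end{thm}

There is also a version with coefficients, parallel to Saito's extension of a variation of Hodge structure to a Hodge module. Let $E$ be an irreducible overconvergent $F$-isocrystal on a smooth dense open $U\subset Z$, with largest generic slope $0$. After shrinking $U$, the slope filtration gives a unit-root quotient $E_0$, that is, a $p$-adic representation of $\pi_1(U)$. Let $\Lambda\subset E_0$ be the unit-root $F$-crystal given by a lattice in this representation.

\begin{thm}\label{coeff}
There is a smallest stable lattice $N(E,\Lambda)\subset\IC_Z(E)$ which induces $\Lambda$, and it underlies a coherent standard $F^{-1}$-gauge. For two such pairs, restriction gives a bijection
\[
\operatorname{Hom}_{\D,\gamma}(N(E,\Lambda),N(E',\Lambda'))\cong\operatorname{Hom}(\Lambda,\Lambda').
\]
\end{thm}

After inverting $p$, the last assertion is a form of the minimal slope theorem of Tsuzuki \cite{T} and D'Addezio \cite{DA}. We do not use their theorem.

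The proofs rest on two finiteness results. First, modulo any power of $p$, the map $\gamma$ carries a coherent $\D$-module into the Frobenius pullback of an $\OO$-coherent subsheaf. This brings in Lyubeznik's finite length theorem \cite{L}, and allows us to lift to $\D$-modules over $W$ the idea of Blickle's minimal roots \cite{Bl2}. Second, the gauge attached to a lattice is coherent. This is not formal, and we prove it for every holonomic module with Frobenius structure, by comparing Hilbert polynomials.

We treat only intersection complexes, and not open direct images. For small $p$ we do not claim that $N_Z$ is self-dual, that the Hodge spectral sequence degenerates, or that $h^{r,s}$ vanishes for $r<0$. The prime $2$ is excluded because Berthelot's theory at level zero requires nilpotent divided powers.

\subsection{Plan of the Paper}
Section 2 collects the results that we quote. Section 3 constructs smallest stable submodules, and Section 4 proves the coherence theorem. In Section 5 we construct the gauges of Theorems \ref{main} and \ref{coeff}. Section 6 contains the comparison with Saito's theory and the proof of Theorem \ref{katz}.

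\subsection{Notations and Conventions}
Varieties are integral. The formal scheme $\X$ is smooth, separated, connected and of finite type over $W$, of relative dimension $n$. It is projective except in Section 3 and in explicitly local statements. We write $\D^{(m)}$ for Berthelot's completed operators of level $m$, and $D=\D/p$. A bar denotes reduction modulo $p$, and $F$ is the absolute Frobenius. Submodules of coherent $\D$-modules are coherent unless we say otherwise.

The algebra $F_*D$ is Azumaya over its center $\Sym\mathcal T_X$. We let $I\subset D$ be the ideal generated by the central elements of positive degree; locally $I=(\partial_1^p,\dots,\partial_n^p)$. A coherent $D$-module is thus a coherent sheaf on $T^*X$. Its \emph{dimension} is that of its support, which is also that of its characteristic variety.

\section{Preliminaries}

\subsection{Arithmetic $\D$-modules at level zero}
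Berthelot's functor $F^*$ is an equivalence from coherent $\D^{(m)}$-modules to coherent $\D^{(m+1)}$-modules, and it commutes with direct images and duality \cite{B2}. The ring $\D^{(m+1)}_\Q$ is flat over $\D^{(m)}_\Q$ \cite[3.5.3]{B1}.

\begin{defn}
A \emph{$\gamma$-module} is a coherent $\D$-module $N$ with a $\D$-linear map $\gamma:N\to F^*N$. A \emph{Frobenius module} is a coherent $\D_\Q$-module $M$ with a $\D_\Q$-linear map $\gamma:M\to F^*M$ which induces an isomorphism $\D^{(1)}_\Q\otimes_{\D_\Q}M\cong F^*M$. It is \emph{effective} if it has a stable lattice. It is \emph{holonomic} if $\bar N$ has dimension at most $n$ for a lattice $N$.
\end{defn}

\begin{thm}[Berthelot, Virrion, Caro]\label{known}
1) The functor
\[
M\mapsto\D^\dagger_\Q\otimes M=\varinjlim_e\,(F^{e*}M,\,F^{e*}\gamma)
\]
is an equivalence from Frobenius modules to coherent $F$-$\D^\dagger_\Q$-modules. It commutes with proper direct images.

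2) If $M$ is holonomic, then $\Ext^i(M,\D_\Q)$ vanishes for $i\ne n$ and is holonomic for $i=n$.

3) If $\X$ is projective, holonomic modules are overholonomic.
\end{thm}

For 1), see \cite[4.5.4]{B2} and \cite[\S\S4--5]{B3}. The sheaves in 2) are right Frobenius modules, so 2) follows from 1) and the homological criterion of \cite{V}. Part 3) is the main result of \cite{C}.

We may therefore use the intermediate extensions of \cite[\S1.4]{AC}. An irreducible overconvergent $F$-isocrystal $E$ on a smooth dense open $U\subset Z$ gives a simple holonomic Frobenius module $\IC_Z(E)$. It is unchanged when $U$ shrinks. It is a subquotient of any holonomic module supported on $Z$ whose restriction to $U$ has $E$ as a subquotient.

Let $V\subset\X$ be an affine open with $Z\cap V\subset U$, and let $i$ be a lift of the immersion of $Z\cap V$. We normalize Frobenius so that $\IC_Z(E)|_V=i_+E$, where $\gamma$ on $E$ is the inverse of $F^*E\to E$. Since $p>2$, the isomorphisms which compare different lifts are defined integrally at level zero \cite[\S2.1]{B2}. Hence the lattices $i_+\OO$ glue. This defines $B_Z$.

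\subsection{Gauges}
Put $\D^+_i=\{P\in\D^{(1)}\mid p^iP\in\D\}$ and $\D^+=\bigcup_i\D^+_i$. Dodd's ring $\widehat\D_\X^{(0,1)}$ is $\R=\bigoplus_{i\in\mathbb Z}\D_i^+$. It has central elements $f$ (the inclusion) and $v$ (multiplication by $p$), of degrees $1$ and $-1$. A \emph{gauge} is a graded $\R$-module $\G$. Put $\G^\infty=\G/(f-1)$ and $\G^{-\infty}=\G/(v-1)$. An \emph{$F^{-1}$-gauge} has in addition an isomorphism between $F^*\G^{-\infty}$ and the $p$-adic completion of $\G^\infty$.

Given a $\D$-lattice $N$ and a $\D^+$-lattice $N^+$ in a coherent $\D_\Q$-module, we put
\[
\G(N,N^+)^i=p^{-i}N\cap N^+.
\]
Gauges of this form are called \emph{standard}. We use the following facts from \cite{D}.

\begin{enumerate}
\item[(G1)] The rings $\R$ and $\D^+$ are locally noetherian, and $\D^+_\Q=\D_\Q$. On coherent $\D^+$-modules, completion is exact and equals $\D^{(1)}\otimes_{\D^+}-$ (2.14, 3.2--3.4).
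\item[(G2)] The ring $\R/f$ is the Rees algebra of the $I$-adic filtration of $D$. It is finite over its center $(\Sym\mathcal T_X)[v]$ (4.13--4.17).
\item[(G3)] The functor $F^*$ identifies graded modules over the Rees algebra of the order filtration of $D$ with graded $\R/v$-modules (4.19).
\item[(G4)] A coherent gauge is standard if $\G^{\pm\infty}$ are $p$-torsion-free and $\G/v$ is $f$-torsion-free (4.9).
\item[(G5)] The proper direct image $\int$ preserves bounded coherent complexes and $F^{-1}$-structures. It induces the level zero direct image on $\G^{-\infty}$. On the derived reduction modulo $v$ it induces, via (G3), the filtered direct image (7.2--7.15).
\end{enumerate}

\section{Smallest Stable Submodules}

\subsection{The operator $\Phi$}
In this subsection $\X=\operatorname{Spf}A$ has coordinates $x_1,\dots,x_n$, and $F(x_j)=x_j^p$. For an $A$-module $N$ we have $F^*N=\bigoplus_ax^a\otimes N$, where $0\le a_j<p$. Given $\gamma:N\to F^*N$, write $\gamma(m)=\sum_ax^a\otimes\gamma_a(m)$.

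For an $A$-submodule $L$, let $\Phi(L)$ be the $A$-submodule generated by the $\gamma_a(L)$. Thus
\[
\Phi(L)\subset L'\iff\gamma(L)\subset F^*L'.
\]
We call $L$ stable if $\Phi(L)\subset L$. The operator $\Phi$ commutes with sums, with morphisms, and (modulo $p^c$) with localization. In a $\gamma$-module we have $\Phi(\D L)\subset\D\Phi(L)$.

\begin{lem}\label{finite}
If $N$ is a $\gamma$-module killed by $p^c$, then $\Phi(N)$ is finitely generated over $A$.
\end{lem}

\begin{proof}
The connection on $F^*N$ is given by
\begin{equation}\label{connection}
\partial_j(g\otimes m)=\partial_j(g)\otimes m+x_j^{p-1}g\otimes p\partial_jm.
\end{equation}
Let $m_1,\dots,m_t$ generate $N$ over $\D$, and let $L$ be the $A$-span of the elements $p^{|\alpha|}\partial^\alpha\gamma_a(m_l)$. Only finitely many of these are nonzero. The module $L$ is preserved by each $p\partial_j$, so $F^*L$ is a $\D$-submodule by \eqref{connection}. It contains each $\gamma(m_l)$. Hence $\Phi(N)\subset L$.
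\end{proof}

We need two theorems about a finitely generated $\bar A$-module $L$ with a map $\gamma:L\to F^*L$. The first, due to Hartshorne--Speiser, Lyubeznik and Gabber, says that the chain $\Phi^e(L)$ stabilizes. See \cite[2.14]{BB}, noting that $\Phi(L)$ is the image of the Cartier operator $\gamma_{(p-1,\dots,p-1)}$. The second says that the unit $F$-module $\mathcal U(L)=\varinjlim F^{e*}L$ has finite length \cite[3.2]{L}. The functor $\mathcal U$ is exact, and $\mathcal U(L)=0$ if and only if $\Phi^e(L)=0$ for some $e$.

\begin{lem}\label{chains}
Let $N$ be a $\gamma$-module killed by $p^c$.

1) For every stable $A$-submodule $L$, the chain $\Phi^e(L)$ stabilizes. We denote its limit by $L^\flat$.

2) The $A$-submodules $L$ with $\Phi(L)=L$ satisfy the descending chain condition.
\end{lem}

\begin{proof}
1) By Lemma \ref{finite}, it suffices to treat an arbitrary finitely generated $A/p^c$-module $L$ with a map $\gamma$. We use induction on $c$. By the case $c=1$ there is an $e$ with
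\[
\Phi^eL=\Phi^{e+1}L+K,\qquad K=\Phi^eL\cap pL.
\]
The module $K$ is stable and is killed by $p^{c-1}$. So, for some $s$, we have $\Phi^sK=\Phi^{s+1}K\subset\Phi^{e+s+1}L$. Applying $\Phi^s$ to the displayed equality gives $\Phi^{e+s}L=\Phi^{e+s+1}L$.

2) All these submodules lie in the finitely generated module $P=\Phi(N)$. Put
\[
\ell(L)=\sum_{j<c}\operatorname{length}\mathcal U\big((L\cap p^jP)/(L\cap p^{j+1}P)\big).
\]
If $L'\subset L$, then $\ell(L')\le\ell(L)$. In case of equality, each graded piece of $L/L'$ is killed by a power of $\Phi$, and hence so is $L/L'$. Since $\Phi(L)=L$, this forces $L'=L$.
\end{proof}

\subsection{The extension theorem}
Now let $\X$ be arbitrary.

\begin{defn}
A $\gamma$-module $N$ is \emph{$F$-pure} if $\gamma(N)$ generates $F^*N$ over $\D^{(1)}$. It is \emph{topologically nilpotent} if $\gamma^e(N)\subset pF^{e*}N$ for some $e$.
\end{defn}

Locally, by Frobenius descent, these conditions read $N=\D\Phi(N)$ and $\Phi^e(N)\subset pN$. Both pass to quotients. The second passes to submodules, by the Artin--Rees lemma. A module with both properties satisfies $N=\D\Phi^e(N)\subset pN$, and so is zero.

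Let $V\subset\X$ be open, and let $B\subset N|_V$ be a $\gamma$-submodule. We say that a $\gamma$-submodule $N'\subset N$ \emph{covers} $B$ if the image of $B$ in $(N/N')|_V$ is topologically nilpotent.

\begin{thm}\label{extension}
1) There is a smallest $\gamma$-submodule $\tau(B)\subset N$ which covers $B$.

2) It is $F$-pure, and $\tau(B)|_V\subset B$. Equality holds if $B$ is $F$-pure.

3) Its formation commutes with restriction to open subsets. For a morphism $u:N\to N_1$ we have $u(\tau(B))=\tau(u(B))$.
\end{thm}

On a formal scheme, a coherent submodule over an open set usually has no extension at all. Part 2) says in particular that $F$-pure submodules do extend.

\begin{proof}
First let $\X=\operatorname{Spf}A$ be as in the previous subsection. A subscript $c$ will denote the image in $N/p^c$. Applying Lemma \ref{chains} on a finite affine cover of $V$ gives a subsheaf $B_c^\flat\subset B_c$.

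Let $\mathcal S_c$ be the set of stable $A$-submodules of $N/p^c$ whose restriction to $V$ contains $B_c^\flat$. It is closed under finite intersections and under $L\mapsto L^\flat$. By Lemma \ref{chains}, we may choose $\tau_c$ minimal among its members with $\Phi(L)=L$. For any $L\in\mathcal S_c$ we then have $(L\cap\tau_c)^\flat=\tau_c$. So $\tau_c$ is the smallest member of $\mathcal S_c$.

We record three properties of $\tau_c$.
\begin{enumerate}
\item[(a)] The sections whose restriction to $V$ lies in $B_c^\flat$ form a member of $\mathcal S_c$. Hence $\tau_c|_V=B_c^\flat$.
\item[(b)] Let $\tau_c'$ be the corresponding module on an affine open $\X'$. Clearly $\tau_c'\subset\tau_c|_{\X'}$. The sections whose restriction to $\X'$ lies in $\tau_c'$ form a member of $\mathcal S_c$, so equality holds.
\item[(c)] The image of $\tau_{c+1}$ belongs to $\mathcal S_c$, and the inverse image of $\tau_c$ belongs to $\mathcal S_{c+1}$. Hence $\tau_{c+1}$ maps onto $\tau_c$.
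\end{enumerate}

On global sections, put $\tau(B)=\varprojlim_c\D\tau_c\subset N$. This is finitely generated because $\Gamma(\X,\D)$ is noetherian. Its image in $N/p^c$ is $\D\tau_c$, by (c). Submodules are $p$-adically closed, so $\tau(B)$ is stable.

By Artin--Rees, a $\gamma$-submodule $N'$ covers $B$ if and only if $B_c^\flat\subset N'_c|_V$ for every $c$. This means that $\tau_c\subset N'_c$ for every $c$, that is, $\tau(B)\subset N'$. This proves 1) in the affine case. By (b) the construction commutes with restriction. Its characterization does not mention coordinates, so it glues.

The submodule $\D\Phi(\tau(B))$ also covers $B$, so $\tau(B)$ is $F$-pure. By (a) we have $\tau(B)|_V\subset B$. The quotient is topologically nilpotent, and so vanishes if $B$ is $F$-pure. Finally, $N_1'\subset N_1$ covers $u(B)$ if and only if $u^{-1}(N_1')$ covers $B$. This gives the last assertion.
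\end{proof}

By 3), $\tau(B)$ makes sense for a $\gamma$-submodule $B\subset M|_V$ of an effective Frobenius module $M$. It can be computed in any large enough stable lattice.

\begin{lem}\label{subobject}
If $N$ is an $F$-pure $\gamma$-submodule of a Frobenius module $M$, then $N_\Q$ is a Frobenius submodule.
\end{lem}

\begin{proof}
The map $\D^{(1)}_\Q\otimes N_\Q\to F^*N_\Q$ is onto by $F$-purity. By flatness it is the restriction of the corresponding isomorphism for $M$.
\end{proof}

We say that $N$ is \emph{generated on $V$} if no nonzero quotient $\gamma$-module of $N$ vanishes on $V$. When $B$ is $F$-pure, $\tau(B)$ is the unique $\gamma$-submodule which restricts to $B$ and is generated on $V$.

\begin{lem}\label{closed}
1) The module $\OO_\X$ is generated on every nonempty open set.

2) Let $s:\X\to\X'$ be a closed immersion. The exact functor $s_+$ preserves $F$-purity and topological nilpotence. If $N$ is generated on $s^{-1}(V')$, then $s_+N$ is generated on $V'$.
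\end{lem}

\begin{proof}
By Nakayama's lemma, all of these properties can be tested modulo $p$. For 1), a stable ideal $J\subset\OO_X$ satisfies $J\subset J^{[p]}$, so it is zero or the unit ideal.

For 2), take local coordinates $(x,t)$ with $\X=\{t=0\}$, and let $F$ raise them to the $p$th power. Then $s_+\bar N=\bigoplus_\alpha\partial_t^\alpha(\bar N\delta)$, where $t\delta=0$. Up to a unit,
\[
\gamma(m\delta)=\sum_ax^a\Big(\prod_jt_j^{p-1}\Big)\otimes\gamma_a(m)\delta.
\]
Thus $\Phi(L\delta)=\Phi(L)\delta$, which gives the first assertion. Let $K\subset s_+\bar N$ be a $\gamma$-submodule which is everything on $V'$. Then $\{m\mid m\delta\in K\}$ is a $\gamma$-submodule of $\bar N$ which is everything on $s^{-1}(V')$. (It is intrinsic, since $\bar N\delta$ is the canonical copy of $\bar N\otimes\omega_{X/X'}$.) So it equals $\bar N$, and $K=s_+\bar N$.
\end{proof}

\section{Coherence of Standard Gauges}

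A gauge $\G(N,N^+)$ need not be coherent, although this is asserted in \cite[Example 4.5]{D}.

\begin{example}
On the affine line let $N=\OO\otimes_WW[a]$, where $a^{2p}=p$ and $\partial\cdot1=a$. Then $\D_1^+N=a^{-p}N$, so $N^+=\D^+N$ equals $N_\Q$. Hence $\G(N,N^+)^i=p^{-i}N$ for all $i$. Since $\D_1^+\cdot p^{-i}N\ne p^{-i-1}N$, this gauge needs new generators in every positive degree.
\end{example}

Frobenius and holonomicity together rule out this behavior.

\begin{thm}\label{coherence}
Let $\X$ be projective, let $M$ be a holonomic Frobenius module, and let $N\subset M$ be any lattice. Then
\[
\G(N):=\G(N,\gamma^{-1}(F^*N))
\]
is a coherent standard $F^{-1}$-gauge.
\end{thm}

Let us first explain the $F^{-1}$-structure. By (G1), the completion of a $\D^+$-lattice $N^+\subset M$ is a $\D^{(1)}$-lattice in $F^*M$, and $N^+$ is its inverse image under $\gamma$. Completion does not change $p^{-c}N^+/p^cN^+$, so every $\D^{(1)}$-lattice arises in this way. Thus $\gamma^{-1}(F^*N)$ is the unique $\D^+$-lattice with completion $F^*N$. The same reasoning shows that every coherent standard $F^{-1}$-gauge $\G$ equals $\G(\G^{-\infty})$.

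Coherence requires two lemmas.

\begin{lem}\label{purelattice}
There is a lattice $N\subset M$ such that $\bar N$ has pure dimension $n$ on $T^*X$.
\end{lem}

\begin{proof}
Let $N'$ be a lattice in the dual module $\Ext^n(M,\D_\Q)$, and put $N=\Ext^n(N',\D)$. Then $N_\Q=M$ by biduality. The support of $\bar N'$ has codimension at least $n$ in the smooth variety $T^*X$. Since $D$ is Azumaya, $\Ext^i(\bar N',D)$ vanishes for $i<n$, and has pure dimension $n$ for $i=n$. We obtain an exact sequence
\[
0\to N\xrightarrow{p}N\to\Ext^n(\bar N',D),
\]
which proves the lemma.
\end{proof}

Choose an ample line bundle $\mathcal L$ on $X$ with $\mathcal T_X\otimes\mathcal L$ ample. On the projective completion $P$ of $T^*X$, the bundle $\mathcal H=\OO_P(1)\otimes\mathcal L$ is ample. For a coherent $\OO_X$-module $K$ put
\[
\chi_i(K)=\chi(X,K\otimes\mathcal L^{pi})=\chi(X,F_*K\otimes\mathcal L^i).
\]
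Now let $K$ be a coherent $D$-module of dimension at most $n$, with a good filtration. For large $i$, the function $\chi(\Fil_iK\otimes\mathcal L^i)$ is the Hilbert polynomial of the sheaf on $P$ defined by $(\gr K)[z]$. It is therefore $e(K)i^n+O(i^{n-1})$. The number $e(K)$ depends only on the $n$-dimensional characteristic cycle, and is additive in $K$.

\begin{lem}\label{hilbert}
For such a module $K$,
\begin{align*}
\chi_i(F^*\Fil_iK)&=p^ne(K)i^n+O(i^{n-1}),\\
\chi_i(K/I^{i+1}K)&\le p^ne(K)i^n+O(i^{n-1}).
\end{align*}
\end{lem}

\begin{proof}
The first formula follows from the projection formula, as $F_*\OO_X$ is locally free of rank $p^n$.

For the second, $\bigoplus_iF_*\Fil_{pi}K$ is finitely generated over $\Sym(\mathcal T_X\oplus\OO_X)$. It defines a coherent sheaf $\mathcal K$ on $P$ which extends $K$, and
\[
\chi(\mathcal K\otimes\mathcal H^i)=e(K)(pi)^n+O(i^{n-1}).
\]
Let $\mathcal I$ be the ideal of the zero section in $P$. Then
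\[
\chi_i(K/I^{i+1}K)=\chi(\mathcal K\otimes\mathcal H^i)-\chi(\mathcal I^{i+1}\mathcal K\otimes\mathcal H^i).
\]
Blow up $\mathcal I$, with exceptional divisor $\Theta$. For large $i$, the last term equals $\chi(\mathcal K'\otimes\mathcal H(-\Theta)^i)$ for a fixed coherent sheaf $\mathcal K'$ of dimension at most $n$. The bundle $\mathcal H(-\Theta)$ is the pullback of an ample bundle on the projectivized cotangent bundle, so it is nef. Hence the coefficient of $i^n$ in the last term is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coherence}]
Each $\G(N,N^+)^i$ is coherent over $\D$. Any two such gauges in $M$ embed in one another after multiplication by a power of $p$. Since $\R$ is locally noetherian, it suffices to prove coherence for one pair $(N,N^+)$. We may assume $n>0$.

Take $N$ as in Lemma \ref{purelattice}, put $N^+=\D^+N$, and write $\G=\G(N,N^+)$. The completion of $N^+$ is $F^*N_1$ for some lattice $N_1\subset M$. As $N$ and $N_1$ are commensurable, their reductions have the same class in the Grothendieck group of modules of dimension at most $n$. In particular $e(\bar N_1)=e(\bar N)$, and they have the same finite generic rank $\rho$ over $\OO_X$. This is where the Frobenius structure is used.

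For $j\ge0$, let $\G_j\subset\G$ be the coherent subgauge generated in degrees at most $j$. Define
\[
C_j^i=\operatorname{im}(p^i\G_j^i\to\bar N),\qquad
H_{j,i}=\operatorname{im}(\G_j^i\to F^*\bar N_1).
\]
By (G2), $C_0^i=I^i\bar N$. By (G3), $H_{j,\bullet}$ is the Frobenius pullback of a good filtration of $\bar N_1$. Put $R_j=\bigoplus_iC_j^i$ and $Q_j=R_j/R_0$. We shall show that the chain $R_j$ stabilizes.

Fix $j$. Let $S$ be the kernel of $\G_j/v\to\bigoplus_iH_{j,i}$, and let $T$ be the kernel of $\G_j/f\to R_j$. These are the $f$-power torsion and the $v$-power torsion, respectively. Each of the four modules
\[
S,\qquad T,\qquad Q_j,\qquad \textstyle\bigoplus_iH_{j,i}/H_{0,i}
\]
has a finite filtration whose quotients are coherent over $\R/(f,v)$, and so over $\Sym\mathcal T_X$. For large $i$, the value of $\chi_i$ on the piece of degree $i$ or $i+1$ of any of them is therefore nonnegative.

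Consider the Koszul complex $\G_j^a\to\G_j^{a+1}\oplus\G_j^{a-1}\to\G_j^a$ of $(f,v)$. Both $f$ and $v$ are injective on $\G_j$. So this complex is quasi-isomorphic to each of
\[
(\G_j/v)^{a-1}\xrightarrow{f}(\G_j/v)^a,\qquad
(\G_j/f)^{a+1}\xrightarrow{v}(\G_j/f)^a.
\]
Its cohomology is $\OO_X$-coherent. Computing its class in the Grothendieck group in these two ways gives
\[
[H_{j,a}/H_{j,a-1}]+[S^a]-[S^{a-1}]=[C_j^a/C_j^{a+1}]+[T^a]-[T^{a+1}].
\]
All terms vanish for $a<0$. Summing over $a\le i$ and rearranging, we obtain
\begin{equation}\label{identity}
[Q_j^{i+1}]+[S^i]+[T^{i+1}]+[H_{j,i}/H_{0,i}]=[\bar N/I^{i+1}\bar N]-[H_{0,i}].
\end{equation}

The right side does not depend on $j$. By Lemma \ref{hilbert} and the equality $e(\bar N_1)=e(\bar N)$, its value under $\chi_i$ is at most $ci^{n-1}$ for a constant $c$. Thus, for each $j$,
\begin{equation}\label{bound}
\chi_i(Q_j^{i+1})\le ci^{n-1}\quad\text{for all large }i.
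\end{equation}
We may also take generic ranks in \eqref{identity}. Choose $i_0\geq0$ such that $H_{0,i_0}$ has rank $\rho$. Then $Q_j^i$ has rank zero unless $1\le i\le i_0$. So the total generic rank of $Q_j$ over $\OO_X$ is at most $i_0\rho$.

Regard $R_j$ as a coherent sheaf on $T^*X\times\mathbb A^1$, where $v$ is the coordinate on $\mathbb A^1$. It is a subsheaf of $\bar N[v^{\pm1}]$, so it has pure dimension $n+1$. The sheaf $Q_j$ is supported on $v=0$, and so has dimension at most $n$. Its $n$-dimensional cycle is conical and increases with $j$. The rank estimate bounds the multiplicity of the zero section in this cycle. The estimate \eqref{bound} bounds the total projective degree of the other components. Hence the cycle is constant for $j\ge j_0$.

For such $j$, the quotient $R_j/R_{j_0}$ has codimension at least $n+2$. The coherent sheaf
\[
\Ext^n(\Ext^n(R_j,\OO),\OO)
\]
on $T^*X\times\mathbb A^1$ is then independent of $j$. It contains $R_j$, by purity. So the chain $R_j$ stabilizes.

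For large $j$, therefore, $p^i\G^i$ and $p^i\G_j^i$ have the same image in $\bar N$, for every $i$. The kernel of $p^i:\G^i\to\bar N$ is $\G^{i-1}$, so $\G^i=\G_j^i+\G^{i-1}$. The two gauges agree in degrees at most $0$, and induction on $i$ gives $\G=\G_j$.
\end{proof}

For $\G=\G(N)$, define filtrations of $\bar N$ by
\[
F^*\Fil_i=\operatorname{im}(\gamma:\G^i\to F^*\bar N),\qquad
C^i=\operatorname{im}(p^i:\G^i\to\bar N).
\]
The filtration $\Fil$ is good, by the theorem and (G3). Both $F^*\gr^{\Fil}_i$ and $\gr_C^i$ equal $\G^i/(\G^{i-1}+p\G^{i+1})$; this is the Cartier isomorphism. If $N$ is stable, then $\G^0=N$ and $\G^{-1}=pN$, so that
\begin{equation}\label{filzero}
\Fil_{-1}=0,\qquad\Fil_0=\Phi(\bar N).
\end{equation}

\section{The Intersection Cohomology Gauge}

\subsection{Existence of stable lattices}

\begin{lem}\label{effective}
Effectivity is local on $\X$. It passes to subquotients, and to the cohomology sheaves of proper direct images.
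\end{lem}

\begin{proof}
Start with any lattice $N_0$. Let $N_{e+1}$ be the smallest submodule containing $N_e$ with $\gamma(N_e)\subset F^*N_{e+1}$. Locally it is $N_e+\D\Phi(N_e)$. The module is effective exactly when this chain stabilizes, which is a local condition.

A stable lattice induces one on each subquotient. If $q$ is proper and $N$ is stable, then $\mathcal H^jq_+N$ is coherent. It is a $\gamma$-module through
\[
\mathcal H^jq_+^{(0)}N\to\mathcal H^jq_+^{(1)}F^*N\cong F^*\mathcal H^jq_+^{(0)}N.
\]
Its quotient by $p$-power torsion is a stable lattice in $\mathcal H^jq_+N_\Q$.
\end{proof}

\begin{lem}\label{generators}
Let $\X=\operatorname{Spf}A$ be as in Section 3.1. Suppose that $\D_\Q^\dagger\otimes M$ has generators $m_1,\dots,m_t$ with $\gamma(m_j)=\sum_la_{jl}\otimes m_l$ and $a_{jl}\in A$. Then $M$ is effective.
\end{lem}

\begin{proof}
For large $e$, the $m_j$ come from generators of $F^{e*}M$ over $\D_\Q^{(e)}$, and the given relations hold in $F^{(e+1)*}M$. Let $N\subset M$ be generated over $\D$ by their components in the decomposition $F^{e*}M=\bigoplus_{0\le a_l<p^e}x^a\otimes M$. Then $F^{e*}N$ contains the $m_j$, so $N$ is a lattice. The relations give $(F^{e*}\gamma)(m_j)\in F^{e*}(F^*N)$. Taking components, we find $\gamma(N)\subset F^*N$.
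\end{proof}

\begin{prop}\label{ICeffective}
If $E$ is irreducible with generic slopes at most $0$, then $\IC_Z(E)$ is effective.
\end{prop}

\begin{proof}
We use Kedlaya's semistable reduction theorem \cite{Ke}; for constant $E$, de Jong's alterations suffice. It gives a generically \'etale alteration $\pi:Y\to Z$, with $Y$ smooth and projective, on which $\pi^*E$ extends to a log $F$-isocrystal $E_{\log}$. The residues along the strict normal crossings boundary $\Delta$ are nilpotent.

Embed $Y$ in the special fibre of $\X\times\mathbb P^m$, with projection $q$ to $\X$. Let $M$ be the Frobenius module on $\X\times\mathbb P^m$ given by the direct image of $\pi^*E$ from $Y\setminus\Delta$. Generically $E$ is a summand of $\pi_*\pi^*E$, so $\IC_Z(E)$ is a subquotient of $\mathcal H^0q_+M$. By Lemma \ref{effective}, it suffices to prove that $E_{\log}({}^\dagger\Delta)$ is effective on a local lift $\operatorname{Spf}A$ of $Y$. Choose coordinates in which $\Delta$ is defined by $y=x_1\cdots x_r$.

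Let $L_0$ be a reflexive $A$-lattice in the projective $A_\Q$-module $E_{\log}$. The generic slopes of $\gamma$ are nonnegative. By the Dieudonn\'e--Manin classification, there is a $c$ such that $\gamma^e(L_0)\subset p^{-c}F^{e*}L_0$ for all $e$, after localizing at $(p)$. By reflexivity this holds over $A$. Thus $L=\sum_{e\ge0}\Phi^e(L_0)$ is a finitely generated stable $A$-lattice.

By \cite[\S2.2]{CT}, $E_{\log}({}^\dagger\Delta)$ is obtained from $y^{-1}E_{\log}$ by extending scalars from logarithmic operators to $\D^\dagger_\Q$. In particular it is generated by $y^{-1}L$. Since $y^{-1}=y^{p-1}F(y^{-1})$, the module $y^{-1}L$ is again stable. Now apply Lemma \ref{generators}.
\end{proof}

\subsection{Constant coefficients}

\begin{proof}[Proof of Theorem \ref{main}, parts 1) and 2)]
Let $V$ be the complement of the singular locus of $Z$. By Lemma \ref{closed}, $B_Z$ is $F$-pure, and is generated on every open subset of $V$ which meets $Z$. By Proposition \ref{ICeffective} we may put
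\[
N_Z=\tau(B_Z)\subset\IC_Z.
\]
Theorem \ref{extension} shows that $N_Z$ is $F$-pure and that $N_Z|_V=B_Z$. By Lemma \ref{subobject} and the simplicity of $\IC_Z$, it is a lattice. A stable lattice which contains $B_Z$ near the generic point of $Z$ contains it on all of $V$, and hence contains $N_Z$. This proves 1).

Theorem \ref{coherence} gives the gauge $\G_Z=\G(N_Z)$ and the two filtrations. By \eqref{filzero} and $F$-purity, $\Fil_0$ generates $\bar N_Z$.

Let $L\subset\Fil_0$ be a stable coherent $\OO_X$-submodule which agrees with $\Fil_0$ at the generic point of $Z$. Minimality gives $DL=\bar N_Z$. Modulo $p$, formula \eqref{connection} shows that $F^*L$ is a $D$-submodule, so it contains $\gamma(DL)$. Hence $\Fil_0\subset L$.

Now $\gamma$ makes $\omega_X\otimes\Fil_0$ a Cartier module \cite[\S5]{BB}. On $V$ it is $\omega_Z$ with its Cartier operator. We have just shown that its image in the sheaf of rational top forms on $Z$ has no proper nonzero coherent Cartier submodule. This characterizes $\tau(\omega_Z)$.
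\end{proof}

\subsection{General coefficients}

\begin{proof}[Proof of Theorem \ref{coeff}]
Choose an affine open $V$ such that $U=Z\cap V$ carries the slope filtration \cite{Ka}, and let $i$ lift $U\to V$. Let $E_-$ be the kernel of $E\to E_0$. We say that a lattice \emph{induces} $\Lambda$ if its restriction to $V$ has image $i_+\Lambda$ in $i_+E_0$.

The slope estimate in the proof of Proposition \ref{ICeffective} gives a stable lattice in $E$. Rescale it so that its image contains $\Lambda$, and let $L$ be the inverse image of $\Lambda$ in it. On $E_-$ the slopes of $\gamma$ are positive, so the same estimate shows that $\gamma^e$ tends to zero. Hence every $\gamma$-submodule of $i_+E_-$ is topologically nilpotent.

Put $B=i_+L$ and $N=\tau(B)$. The cokernel of $N|_V\to i_+\Lambda$ is $F$-pure and topologically nilpotent, so $N$ induces $\Lambda$. It is a lattice, by Lemma \ref{subobject} and simplicity. If $N_1$ is another stable lattice inducing $\Lambda$, then $(B+N_1|_V)/N_1|_V$ is a quotient of $(B+N_1|_V)\cap i_+E_-$. So $N_1$ covers $B$, and contains $N$. Thus $N=N(E,\Lambda)$, and Theorem \ref{coherence} supplies the gauge.

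Use primes for the second pair. A nonzero morphism $N\to N'$ is an isomorphism after inverting $p$, so it is nonzero on $E_0$. Conversely, let $h:\Lambda\to\Lambda'$ be a morphism, and put
\[
\Gamma=\tau\big(i_+(L\times_{\Lambda'}L')\big)\subset\IC_Z(E)\oplus\IC_Z(E').
\]
By Theorem \ref{extension}, the first projection of $\Gamma$ is $N$, and the second lies in $N'$. By Lemma \ref{subobject}, $\Gamma_\Q\cap\IC_Z(E')$ is a Frobenius submodule. Its restriction to $V$ lies in $i_+E'_-$, so it is a proper submodule and hence zero. Therefore $\Gamma$ is the graph of a morphism $N\to N'$, and this morphism induces $h$.
\end{proof}

\section{Applications}

\subsection{Comparison with Saito's filtration}
Let $R\subset\mathbb C$ be a smooth finitely generated $\mathbb Z$-algebra. Let $X_R$ be smooth and projective over $R$, and let $Z_R\subset X_R$ be closed, with $Z_{\mathbb C}$ integral. Let $(\mathcal M_R,\Fil)$ be a model of Saito's filtered module $\IC_{Z_{\mathbb C}}$, indexed so that $\Fil_0$ is its first nonzero step. The following is the precise form of Theorem \ref{main}, part 3).

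\begin{thm}
After inverting a nonzero element of $R$, the following holds for every finite field $k$ and every map $R\to W(k)$. The lattice $N_{Z_k}$ is the $p$-adic completion of $\mathcal M_R\otimes_RW(k)$, and
\[
(\bar N_{Z_k},\Fil)\cong(\mathcal M_R,\Fil)\otimes_Rk.
\]
\end{thm}

\begin{proof}
Choose an ample divisor of $X_R$, with complement $V$, such that $U=Z_R\cap V$ is smooth and dense in $Z_R$. Choose a resolution $\pi:Y\to Z_R$ which is an isomorphism over $U$, with normal crossings boundary $\Delta$. We localize $R$ as needed throughout.

By \cite[Corollary 9.5]{D}, the completion $N$ of $\mathcal M_R\otimes_RW(k)$ underlies a coherent standard $F^{-1}$-gauge whose Hodge filtration is the reduction of Saito's. This gauge is necessarily $\G(N)$. By construction, $N$ is the image of $\mathcal H^0\pi_+\OO$ in the Frobenius module $\mathcal H^0\pi_+\OO({}^\dagger\Delta)_\Q$. In particular $N$ is stable and $N|_V=B_{Z_k}|_V$. The latter Frobenius module is the direct image of $\OO$ from $U_k$, so it contains $\IC_{Z_k}$. To prove $N=N_{Z_k}$, it therefore suffices to show that $N$ is generated on $V$.

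Saito's theorem gives $\omega_X\otimes\Fil_0=\pi_*\omega_Y$ \cite{S}. As $\mathcal M_{\mathbb C}$ is simple, it is generated by $\Fil_0$. Both statements spread out over $R$. By the theorem of Hara and Mehta--Srinivas \cite{H,MS}, we may also assume $\pi_*\omega_{Y_k}=\tau(\omega_{Z_k})$.

Let $K\subset\bar N$ be a $\gamma$-submodule which is everything on $V$. By \eqref{filzero}, $\omega_X\otimes(K\cap\Fil_0)$ is a nonzero Cartier submodule of $\tau(\omega_{Z_k})$, so it is the whole test module. Hence $K\supset D\cdot\Fil_0=\bar N$. Nakayama's lemma finishes the proof.
\end{proof}

\subsection{Mazur's theorem for intersection cohomology}
We first remove the dependence on the embedding.

\begin{prop}\label{embedding}
Let $g:\X\to\X'$ be a closed immersion, or a projection $\X'\times\mathbb P^m\to\X'$. If $g|_Z$ is a closed immersion, then $\int_g\G_Z\cong\G_{g(Z)}$.
\end{prop}

\begin{proof}
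We have $g_+\IC_Z=\IC_{g(Z)}$. A coherent standard $F^{-1}$-gauge is determined by its lattice. So it suffices to check, locally on $\X'$, that $\int_g\G_Z$ is a standard gauge in cohomological degree zero, and that $g_+N_Z=N_{g(Z)}$.

Suppose that $g$ is a closed immersion. Modulo each power of $p$, the transfer bimodule is locally free over $\R$ \cite[Lemma 8.11]{D}. Thus $\int_g\G_Z$ is locally the degreewise completion of a direct sum of shifts of $\G_Z$. It is standard by (G4). The lattice $g_+N_Z$ is generically $B_{g(Z)}$, and Lemma \ref{closed} shows that it equals $N_{g(Z)}$.

Suppose that $g$ is a projection. Locally on $\X'$, the map $Z\to\mathbb P^m$ extends to a section $s$ of $g$. By the first case, and the local nature of $\tau$, we have $\G_Z=\int_s\G_{g(Z)}$ there. Now apply $\int_g$.
\end{proof}

Any two embeddings of $Z$ can be compared through a product of projective spaces. By (G5), the proposition therefore gives the independence asserted in Theorem \ref{katz}. The remaining argument is the classical one for Theorem \ref{classical}, written in terms of gauges.

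\begin{proof}[Proof of Theorem \ref{katz}]
Let $K$ be the direct image of $\G_Z$ to $\operatorname{Spf}W$, shifted by $[-d]$. By (G5), it is a bounded coherent complex over $W[f,v]/(fv-p)$. This ring is regular and graded local, with maximal ideal $(f,v)$. So we may take $K$ to be a bounded complex of finite graded free modules whose differential vanishes modulo $(f,v)$.

Again by (G5), we have
\[
H^i(K^{-\infty})=IH^i(Z/W),\qquad H^i(K^{\infty})=F^*IH^i(Z/W).
\]
Moreover, the part of $K/(f,v)$ of degree $d-r$ computes the hypercohomology of $I\Omega_Z^r[-r]$, up to a Frobenius twist. Hence the $i$th term of $K$ has exactly $h^{r,i-r}(Z)$ generators of degree $d-r$. This proves the finiteness statements.

After inverting $p$, both $K^{\pm\infty}$ are identified with the degree zero part of $K_\Q$, and this identification induces $\gamma$. A generator $e$ of degree $a$ gives the basis vector $v^ae$ of $K^{-\infty}$ and the basis vector $f^{-a}e=p^{-a}v^ae$ of $K^\infty$. So, on the $i$th term, the map $\varphi=p^d\gamma^{-1}:K^\infty_\Q\to K^{-\infty}_\Q$ is diagonal, and the entry $p^r$ occurs $h^{r,i-r}(Z)$ times.

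Consider two lattices $L,L'$ in a vector space over $W_\Q$. The number of elementary divisors of $L'$ relative to $L$ with exponent at most $t$ is the minimal number of generators of $L'/(L'\cap p^{t+1}L)$. This number cannot increase when we pass to the induced lattices in a subspace or a quotient. Applying this to cohomology, we see that the polygon of elementary divisors of $\varphi$ on $IH^i(Z/W)/\text{torsion}$ lies on or above the Hodge polygon. The Newton polygon lies on or above the polygon of elementary divisors \cite[1.4.1]{Ka}. This proves 1).

Under the hypothesis of 2), each term of $K$ has the same rank as the corresponding cohomology. So all differentials vanish, and $IH^i(Z/W)$ is free. The $r$th step of the Hodge filtration, that is, the image of $\Fil_{d-r}$, has Frobenius pullback spanned by the generators of degree at most $d-r$. These are exactly the basis vectors on which the diagonal map $\varphi$ is divisible by $p^r$.
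\end{proof}

\begin{thebibliography}{ACr}
\bibitem[A]{A} T. Abe, \emph{Explicit calculation of Frobenius isomorphisms and Poincar\'e duality in the theory of arithmetic $\D$-modules}, Rend. Semin. Mat. Univ. Padova 131 (2014).
\bibitem[AC]{AC} T. Abe, D. Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018).
\bibitem[ACr]{ACr} T. Abe, R. Crew, \emph{Integral $p$-adic cohomology theories}, preprint, 2021.
\bibitem[B1]{B1} P. Berthelot, \emph{$\D$-modules arithm\'etiques I}, Ann. Sci. \'Ec. Norm. Sup\'er. 29 (1996).
\bibitem[B2]{B2} P. Berthelot, \emph{$\D$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).
\bibitem[B3]{B3} P. Berthelot, \emph{Introduction \`a la th\'eorie arithm\'etique des $\D$-modules}, Ast\'erisque 279 (2002).
\bibitem[BO]{BO} P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton, 1978.
\bibitem[Bl1]{Bl1} M. Blickle, \emph{The intersection homology $D$-module in finite characteristic}, Math. Ann. 328 (2004).
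\bibitem[Bl2]{Bl2} M. Blickle, \emph{Minimal $\gamma$-sheaves}, Algebra Number Theory 2 (2008).
\bibitem[BB]{BB} M. Blickle, G. B\"ockle, \emph{Cartier modules: finiteness results}, J. Reine Angew. Math. 661 (2011).
\bibitem[C]{C} D. Caro, \emph{Stabilit\'e de l'holonomie sur les vari\'et\'es quasi-projectives}, Compos. Math. 147 (2011).
\bibitem[CT]{CT} D. Caro, N. Tsuzuki, \emph{Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. 176 (2012).
\bibitem[DA]{DA} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).
\bibitem[D]{D} C. Dodd, \emph{Differential operators, gauges, and mixed Hodge modules}, arXiv:2210.12611.
\bibitem[ESS]{ESS} V. Ertl, A. Shiho, J. Sprang, \emph{Integral $p$-adic cohomology theories of open and singular varieties}, preprint, 2021.
\bibitem[H]{H} N. Hara, \emph{Geometric interpretation of tight closure and test ideals}, Trans. Amer. Math. Soc. 353 (2001).
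\bibitem[Ka]{Ka} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Ke]{Ke} K. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, IV}, Compos. Math. 147 (2011).
\bibitem[L]{L} G. Lyubeznik, \emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$}, J. Reine Angew. Math. 491 (1997).
\bibitem[M]{M} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973).
\bibitem[MS]{MS} V. Mehta, V. Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. 1 (1997).
\bibitem[S]{S} M. Saito, \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. 52, Part 2 (1991).
\bibitem[T]{T} N. Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. 231 (2023).
\bibitem[V]{V} A. Virrion, \emph{Dualit\'e locale et holonomie pour les $\D$-modules arithm\'etiques}, Bull. Soc. Math. France 128 (2000).
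\end{thebibliography}

\end{document}
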